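# Houghton groups of groupoids and amenable embeddings of type $F_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach asymptotically rigid groups to ample groupoids and study their finiteness properties through piece complexes. As an application we prove that, for every $n$, every recursively presented amenable group embeds in an amenable group of type $F_n$. The same holds for elementary amenable groups, where the result is sharp, and for sofic groups, groups with the Haagerup property, and groups without free subgroups.

## 1. Introduction

By Higman's theorem [Hig61], a finitely generated group embeds in a finitely presented group exactly when it is recursively presented. For a long time it was unknown whether the larger group can have stronger finiteness properties (see [FFZ26, Question 1.3]). Bartholdi–Mikhailov [BM26] recently obtained type $F_n$ for each finite $n$, and OpenAI [OAI26a] obtained type $F_\infty$. Their groups contain every recursively presented group, and in particular are not amenable.

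One may ask instead for an embedding that stays inside a given class of groups, as in Benli–Grigorchuk–de la Harpe [BGH13, Question 1.14]. Olshanskii–Osin [OO13] embedded every countable amenable group in a finitely generated one. Grigorchuk [Gri98] and Bartholdi [Bar03] found finitely presented amenable overgroups for amenable groups with ascending $L$-presentations. We settle the amenable embedding problem in every finite dimension. Throughout, a *recursively presented* group is a countable group with a recursively enumerable presentation.

**Theorem 1.1.** *Let $n\ge 2$. Every recursively presented amenable group $G$ embeds in an amenable group of type $F_n$. If $G$ is elementary amenable, the larger group can be chosen elementary amenable.*

For finitely generated $G$, the hypothesis of recursive presentability is necessary. The second statement fails for $n=\infty$, because an elementary amenable group of type $F_\infty$ has a bound on the orders of its finite subgroups [Kro93]. Both statements come from a construction that applies to any recursively presented group.

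**Theorem 1.2.** *Every recursively presented group $G$ lies in a group $E$ obtained from $G$ by finite direct products, directed unions, and extensions with quotient $\mathbb Z$, with the following property. For each $n\geq 2$ there is an exact sequence*
$$1\to \bigoplus\nolimits_{\mathbb N}E\to \Gamma\to \bar\Gamma\to 1$$
*in which $\Gamma$ is of type $F_n$ and $\bar\Gamma$ has a finite normal series whose factors are abelian or locally finite.*

**Corollary 1.3.** *Let $n\ge2$.*

1. *Theorem 1.1 remains true with "amenable" replaced by "sofic", by "having the Haagerup property", or by "containing no nonabelian free group".*
2. *Some elementary amenable group of type $F_n$ contains every countable locally finite group.*

Our starting point is the work of Hill–Kwak–Udall–West [HKUW25], which builds on [Bro87, ABKL23]. They adjoin shifts along $r$ rays to the infinitely generated group $\varinjlim \operatorname{Aut}(F_k)$, and show with piece complexes and Brown's criterion that the result is of type $F_{r-1}$. We adjoin such shifts to the stable full group of a groupoid. The groupoid is made from a skeleton of a $K(E,1)$ by inflating each cell to a Euclidean space in which its neighbors lie far apart. Then $E$ occurs as isotropy only at isolated points, and all isotropy at infinity is abelian.

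Since $E$ need not be finitely presented, Brown's criterion does not apply directly. We use a piece complex for each point of the unit space to show that the obstruction to type $FP_{m+1}$ is a *trivial* module. That module is then controlled by ordinary homology, which a theorem of Li [Li25] makes computable.

Several ingredients come from elsewhere. Working with syzygies modulo finitely generated submodules follows [BM26]. Finite presentability of a full group is obtained from a central cover and a finitely generated multiplier, as in [OAI26b], and the centrality argument is modeled on the one for $K_2$ [Mil71, §5]. The role of the redundant coordinates in Section 4 is suggested by the tameness of Bieri–Strebel [BS80]. Finiteness properties of piecewise translation groups of orthants were studied by Bieri–Sach [BS22].

### Open questions

We do not know whether every recursively presented amenable group embeds in an amenable group of type $F_\infty$. Our method cannot show this, since it preserves elementary amenability. We also do not know whether $\Gamma$ can be given solvable word problem when $G$ has one.

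### Outline of paper

Section 2 defines groupoid Houghton groups. In Section 3 we realize a skeleton of a $K(E,1)$ by a complex governed by one integer counter, and in Section 4 we turn this complex into a groupoid. Section 5 proves finite presentability. Section 6 treats the piece complexes and higher finiteness properties, and Section 7 completes the proofs.

## 2. Groupoid Houghton groups

Let $\mathcal G$ be a Hausdorff étale groupoid whose unit space $X$ is compact and totally disconnected. A *finite object* is a finite disjoint union of clopen subsets of $X$. Put $\Lambda=\{1,\dots,r\}\times\mathbb N$. An *object with $r$ ends* is a space $P=P_0\sqcup (X\times\Lambda)$ with $P_0$ a finite object. The copies of $X$ in $X\times\Lambda$ are its *tracks*, and the $r$ copies of $R=X\times\mathbb N$ are its *rays*. Adding one point at the end of each ray gives a compact space $\hat P$.

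An *embedding* of one object in another is a continuous injection, together with a continuous choice of arrow of $\mathcal G$ from each point to its image. We require it to be *asymptotically rigid*: on all but finitely many tracks of each ray it is a translation $(x,k)\mapsto(x,k+d)$ into a ray, with identity arrows. Images of embeddings and their complements are again objects.

**Definition 2.1.** The *groupoid Houghton group* $\Gamma(P)$ consists of the bijective self-embeddings of $P$ that fix each end and whose $r$ translation lengths sum to zero. Let $N(P)$ be the subgroup on which all translation lengths vanish.

For trivial $\mathcal G$ this is Houghton's group $H_r$. In general, $H_r$ acts on $X\times\Lambda$ by permuting tracks. If $P'\subset P$ then $\Gamma(P')\le\Gamma(P)$, and disjoint subobjects give commuting subgroups.

**Lemma 2.2.** *Let $P$ have $r\ge1$ ends.*

1. *$\Gamma(P)$ is transitive on the embeddings of a given finite object. If $r\ge2$, it is transitive on the embeddings of $R$ with a given end. The stabilizer of an embedding $\phi$ is $\Gamma(P\setminus\operatorname{im}\phi)$.*
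2. *If $P=U_1\sqcup\dots\sqcup U_k\sqcup B$ and $B$ has an end, then the groups $\Gamma(U_i\sqcup B)$ generate $\Gamma(P)$. If $U$ is a finite object, then $\Gamma(U\sqcup B)$ is generated by $\Gamma(B)$ and one more element.*

*Proof.* Two embeddings of a finite object with disjoint images are exchanged by an involution, which we call a *swap*. Any two embeddings are disjoint from a third one lying in unused tracks. This gives the first claim. Two embeddings of $R$ with the same end agree on a tail after applying a shift from another ray, and the first claim applies in the complement of that tail. The description of the stabilizer is immediate.

For (2), multiply a given element by shifts so that it is supported on a finite object $W$. Swapping each $W\cap U_i$ with a copy in $B\setminus W$ conjugates it into $\Gamma(B)$. If $U$ is finite we may swap all of $U$, and by (1) these swaps are conjugate under $\Gamma(B)$. ∎

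**Proposition 2.3.** *If all the groupoid homology groups $H_j(\mathcal G)$ are finitely generated and $r\geq1$, then so are all $H_j(N(P))$ and $H_j(\Gamma(P))$.*

*Proof.* Finite objects and their isomorphisms form a symmetric monoidal groupoid. Let $\mathbb K$ be its $K$-theory spectrum. Li's theorem [Li25, Theorem A] states that $\tilde H_*(\mathbb K)\cong H_*(\mathcal G)$. Since $\mathbb K$ is connective, Serre's theory shows that its homotopy groups, and hence the homology groups of $\Omega_0^\infty\mathbb K$, are finitely generated.

Every finite object is a summand of a finite union of tracks, and $N(P)$ is the union of the automorphism groups of $P_0$ together with finitely many tracks. So the group completion theorem [MS76] gives $H_*(N(P))\cong H_*(\Omega^\infty_0\mathbb K)$. Finally, $\Gamma(P)/N(P)\cong\mathbb Z^{r-1}$. ∎

## 3. Affine complexes

**Definition 3.1.** An *affine complex* is a $\Delta$-complex whose simplices are split into finitely many *families*, each identified with $\mathbb Z$ or with $\{0\}$, so that every face map sends each family into one family by an injective affine map.

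**Theorem 3.2.** *Let $E$ be recursively presented and normally generated by an element $t$. Suppose that $\mathbb Z\to E$, $1\mapsto t$, is an isomorphism on integral homology. For each $n\ge2$ there is an affine complex $Z$ with finitely many components, each having an $n$-connected universal cover. The fundamental group of each component is $E$ or trivial, and $E$ occurs.*

We first allow many counters and then reduce to one. We use freely that the Grothendieck construction on a diagram of posets realizes its homotopy colimit [Tho79].

### 3.1. Definable complexes

A subset of $\mathbb N^k$ is *definable* if it is first-order definable in $(\mathbb N,+)$. Such a set is decidable. It is also a finite disjoint union of sets $v_0+\mathbb Nv_1+\dots+\mathbb Nv_e$ with $v_1,\dots,v_e$ linearly independent [GS66, ES69]. A finite-dimensional simplicial complex is *definable* if its vertices and simplices form definable sets. Barycentric subdivision preserves definability.

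**Lemma 3.3.** *If $Y$ is definable and $S\subset Y$ is a recursively enumerable subcomplex, then $Y\cup\operatorname{Cone}(S)$ is homotopy equivalent to a definable complex.*

*Proof.* After subdividing, $S$ is the full subcomplex on a recursively enumerable vertex set $V$. Choose a counter machine that halts on the input $v$ exactly when $v\in V$ [Min67]. Its initial configuration $c_v$ and its step function $c\mapsto c^+$ are definable.

For each vertex $v$ we define a graph $T_v$. Its vertices are a symbol $b$ and the triples $(i,j,c)$, where $i,j\in\mathbb N$ and $c$ is any configuration. Each triple has one outgoing edge, which ends at
$$\begin{cases} b&\text{if $c$ is halting,}\\ (i,j-1,c^+)&\text{if $c$ is not halting and $j>0$,}\\ (i+1,i+1,c_v)&\text{otherwise.}\end{cases}$$
There are no directed cycles, so $T_v$ is a forest. Every vertex flows to $b$ or to some $(i,i,c_v)$. Put $a=(0,0,c_v)$. If $v\in V$, every vertex flows to $b$, and $T_v$ is a tree. If $v\notin V$, all the $(i,i,c_v)$ lie on the forward path of $a$, which avoids $b$. So $T_v$ consists of two trees, containing $a$ and $b$ respectively.

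Consider the diagram $\sigma\mapsto\prod_{v\in\sigma}T_v$ on the face poset of $Y$, whose maps insert $a$ in the new coordinates. It has a subdiagram consisting of the points with some coordinate equal to $b$. Applying the Grothendieck construction to the cell posets gives definable posets $\mathcal Q\supset\mathcal Q_b$ of finite height.

The definable complex $|\mathcal Q|\cup\operatorname{Cone}|\mathcal Q_b|$ is the pointed homotopy colimit of the smash products $\bigwedge_{v\in\sigma}(T_v,b)$. Replacing each $T_v$ by $\pi_0T_v$ turns this diagram into $S^0$ when $\sigma\cap V=\emptyset$, and into a point otherwise. So the homotopy colimit is the face poset of $Y$ with the subposet $\{\sigma:\sigma\cap V\neq\emptyset\}$ coned off. That subposet deformation retracts onto the face poset of $S$ by $\sigma\mapsto\sigma\cap V$. ∎

**Lemma 3.4.** *There is a connected definable complex $Y$ with $\pi_1Y\cong E$ and $\pi_iY=0$ for $2\le i\le n$.*

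*Proof.* Let $\Delta$ be the cone on the $n$-skeleton of the simplex with vertex set $\mathbb N$. For definable $Y$, let $Y\times\Delta$ be the complex whose simplices are the sets of pairs projecting to simplices in both factors. It is definable and homotopy equivalent to $Y$.

Let $f:S\to Y$ be a computable simplicial map from a recursively enumerable complex of dimension at most $n$. The graph of $f$ is a recursively enumerable subcomplex of $Y\times\Delta$. By Lemma 3.3, the mapping cone of $f$ has a definable model.

Start with a wedge of circles indexed by the generators of $E$, and cone off a wedge of circles representing the relators. Then, for $p=2,\dots,n$ in turn, cone off the wedge of all based simplicial maps from iterated barycentric subdivisions of $\partial\Delta^{p+1}$. ∎

### 3.2. Reduction to one counter

**Lemma 3.5.** *For each definable complex $Y$ there are a $\Delta$-complex $Y'\simeq Y$ and an integer $q$ such that $Y'\times U$ is an affine complex, where $U$ is the set of integers prime to $q$. For each simplex $y$ of $Y'$ and each $u\in U$, the map $j\mapsto(y,u+qj)$ is an injective affine map into one family.*

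*Proof. Step 1: orthants.* Subdivide $Y$ barycentrically, so that each vertex is labeled by a dimension. Write simplices as tuples of vertices ordered by label. The face maps are then coordinate projections.

By induction on dimension, split the simplices into finitely many definable families, each parametrized affinely and bijectively by some $\mathbb N^{e_\tau}$. We arrange that the labels are constant on each family and that each face map sends a family into a family. The families form a finite poset. For $\sigma\geq\tau$ the face map $f_{\sigma\tau}:\mathbb N^{e_\sigma}\to\mathbb N^{e_\tau}$ is affine with nonnegative integer coefficients, and $Y$ is the homotopy colimit of this diagram of sets.

*Step 2: translations.* Write $f'_{\sigma\tau}$ for the linear part of $f_{\sigma\tau}$. Put
$$\Omega_\tau=\{\rho:\rho\ge\tau\}\times\prod_{\sigma\ge\tau}\mathbb N^{e_\sigma},\qquad \varpi_\tau(\rho,a)=f_{\rho\tau}(0)+\sum_{\sigma\ge\tau}f'_{\sigma\tau}(a_\sigma).$$
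For $\sigma\ge\tau$ we have $\Omega_\sigma\subset\Omega_\tau$ by extending by zero, and $\varpi_\tau=f_{\sigma\tau}\varpi_\sigma$ on $\Omega_\sigma$.

Call a nonempty subset of a fiber of $\varpi_\tau$ a *$\tau$-simplex* if, for every $\sigma>\tau$, each coordinate of $a_\sigma$ varies by at most $d_\tau$ on it. On a fiber, $a_\tau$ is determined by the remaining data, so $\tau$-simplices have bounded diameter. We can therefore choose the numbers $d_\tau\ge1$ from the top down so that $\sigma$-simplices are $\tau$-simplices whenever $\sigma>\tau$.

Each fiber of $\varpi_\tau$ is then a contractible complex. To see this, fix a coordinate of some $a_\sigma$ with $\sigma>\tau$. Let $\theta_i$ replace this coordinate by its minimum with $i$, and compensate in $a_\tau$. The maps $\theta_i$ and $\theta_{i-1}$ are simplicial and contiguous, and on a finite subcomplex $\theta_i$ is the identity for large $i$. Treating the coordinates in turn, we push any finite subcomplex into the simplex where $a_\sigma=0$ for all $\sigma>\tau$.

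Let $Y'$ be the order complex of the poset of pairs $(\tau,s)$, with $s$ a $\tau$-simplex, where $(\sigma,s)\le(\tau,s')$ if $\sigma\ge\tau$ and $s\subset s'$. The fibers being contractible, $Y'\simeq Y$.

Consider a chain $(\tau_0,s_0)<\dots<(\tau_p,s_p)$. Subtracting the coordinatewise minimum of $s_p$ leaves one of finitely many chains. That minimum ranges freely over $\prod_{\sigma\ge\tau_0}\mathbb N^{e_\sigma}$. So the simplices of $Y'$ fall into finitely many families, each a coordinate face $\mathbb N^{D'}$ of a fixed orthant $\mathbb N^D$. The face maps are translations by nonnegative vectors.

*Step 3: prime powers.* We use the encoding of Minsky and Conway [Min67, Con72]. Choose distinct primes $p_c$ for $c\in D$, and one spare prime. Let $q$ be the product of all of them. The map $(a,u)\mapsto u\prod p_c^{a_c}$ identifies $\mathbb N^{D'}\times U$ with the set of integers divisible neither by the spare prime nor by any $p_c$ with $c\notin D'$. This set is a union of residue classes modulo $q$, and face maps become multiplications by positive integers. Take the residue classes as the families. ∎

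*Proof of Theorem 3.2.* Apply Lemma 3.5 to the complex of Lemma 3.4, and represent $t$ by an edge loop in $Y'$. The complex $Y'\cup_tD^2$ is simply connected. Its reduced homology vanishes in degrees at most $n$, by the hypothesis on $t$. So it is $n$-connected.

Identify each of the finitely many residue classes of $U$ modulo $q$ with $\mathbb Z$, and modify $Y'\times\mathbb Z$ as follows. Let $\Xi$ have vertex set $\mathbb Z$, an edge from $j$ to $2j$ for every $j$, and a disc filling the loop at $0$. Attach $S^1\times\Xi$ by sending $S^1\times\{j\}$ to the loop $t$ in $Y'\times\{j\}$. Then cone off $S^1\times\{j\}$ for every odd $j$, and join consecutive cone points by edges. After triangulating, the result is an affine complex.

The component containing $Y'\times\{0\}$ deformation retracts onto it. The part attached over $j\ne0$ is a line with capped half-infinite cylinders, which is contractible. So the other component is homotopy equivalent to a wedge of copies of $Y'\cup_tD^2$. ∎

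## 4. The groupoid of an affine complex

Fix $n\ge 2$ and a complex $Z$ as in Theorem 3.2, and subdivide it barycentrically twice. Its families are now indexed by the set $\Sigma$ of nonempty chains in a finite poset. The family $\sigma$ is a group $M_\sigma\in\{\mathbb Z,0\}$ that depends only on the largest element of $\sigma$. For $\tau\subset\sigma$ there are compatible injective affine maps $f_{\sigma\tau}:M_\sigma\to M_\tau$, which are identities when $\max\tau=\max\sigma$.

### 4.1. Blocks and bridges

Give each $\sigma$ a set $C_\sigma$ of *coordinates*, of size $n+3$ if $M_\sigma=\mathbb Z$ and empty otherwise. Put $D_\tau=\bigsqcup_{\sigma\supset\tau}C_\sigma$. Define a surjective homomorphism $\pi_\tau:\mathbb Z^{D_\tau}\to M_\tau$ by sending the basis vector of $c\in C_\sigma$ to the slope of $f_{\sigma\tau}$. Let $K_\tau=\ker\pi_\tau$.

For $\tau\subset\sigma$ we have $K_\sigma\le K_\tau$. Every coordinate has at least two others with the same image under $\pi_\tau$. Hence
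$$K_\tau\to\mathbb Z^2,\quad k\mapsto(k_c,k_{c'})\quad\text{is onto for distinct }c,c'\in D_\tau.\tag{4.1}$$

Let $\bar{\mathbb Z}=\mathbb Z\cup\{\pm\infty\}$, let $X_\tau=\bar{\mathbb Z}^{D_\tau}$, and let $X=\bigsqcup_\tau X_\tau$. For $\tau\subsetneq\sigma$ choose $o_{\sigma\tau}\in\mathbb Z^{D_\tau}$ with $\pi_\tau(o_{\sigma\tau})=f_{\sigma\tau}(0)$. Define the *bridge*
$$\beta_{\sigma\tau}:X_\sigma\to X_\tau,\qquad x\mapsto x+o_{\sigma\tau},$$
where $x$ is extended by zero. It is a homeomorphism onto a clopen set, and $\pi_\tau\beta_{\sigma\tau}=f_{\sigma\tau}\pi_\sigma$ on $\mathbb Z^{D_\sigma}$. For $\upsilon\subsetneq\tau\subsetneq\sigma$, the vector $k_{\sigma\tau\upsilon}=o_{\sigma\tau}+o_{\tau\upsilon}-o_{\sigma\upsilon}$ lies in $K_\upsilon$.

Let $L$ be the free product of the groups $K_\sigma$ and of groups $\langle b_{\sigma\tau}\rangle$ of order two. It acts on $X$ as follows. The factor $K_\sigma$ translates $X_\sigma$, and $b_{\sigma\tau}$ exchanges $X_\sigma$ with $\beta_{\sigma\tau}(X_\sigma)$. Each fixes all other points.

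The *local relators* are the finitely many pairs $(w,U)$ below. Here $k$ runs through a finite symmetric generating set of $K_\sigma$, and $k'$ is the same vector in the factor $K_\tau$.
$$(k,\;X\setminus X_\sigma),\qquad \bigl(b_{\sigma\tau},\;X\setminus(X_\sigma\cup\beta_{\sigma\tau}X_\sigma)\bigr),$$
$$\bigl((k'b_{\sigma\tau})^{-1}b_{\sigma\tau}k,\;X_\sigma\bigr),\qquad\bigl((k_{\sigma\tau\upsilon}b_{\sigma\upsilon})^{-1}b_{\tau\upsilon}b_{\sigma\tau},\;X_\sigma\bigr).$$
In each case $w$ fixes $U$ pointwise. For $x\in X$, let $L(x)$ be the subgroup generated by the elements $gwg^{-1}$ with $g\in L$ and $x\in gU$. An element of $L(x)$ lies in $L(y)$ for all $y$ near $x$.

Let $\mathcal G$ be the étale groupoid with arrows $[\ell,x]:x\to\ell x$, where $\ell\in L/L(x)$. Abstractly, $\mathcal G$ is generated by translations and bridges. Its relations are the group laws of the $K_\sigma$, together with
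$$\beta_{\sigma\tau}k=k\beta_{\sigma\tau}\quad(k\in K_\sigma),\qquad \beta_{\tau\upsilon}\beta_{\sigma\tau}=k_{\sigma\tau\upsilon}\beta_{\sigma\upsilon}.\tag{4.2}$$

### 4.2. Orbits and isotropy

Call a point of $X$ *finite* if all its coordinates are finite. For $y\in X$, let $\Pi_\sigma(y)$ be the set of arrows from points of $X_\sigma$ to $y$, modulo precomposition with translations. By (4.2), the bridges make $\sigma\mapsto\Pi_\sigma(y)$ a diagram of sets. Let $\tilde Z_y$ be its homotopy colimit.

**Proposition 4.1.** *The groupoid $\mathcal G$ is Hausdorff and has finitely many orbits. A translation by a nonzero vector is never an identity arrow. The isotropy groups at finite points are the fundamental groups of the components of $Z$, and the other isotropy groups are free abelian of finite rank. Every $\tilde Z_y$ is $n$-connected.*

*Proof.* Sending a translation to its vector and $\beta_{\sigma\tau}$ to $o_{\sigma\tau}$ respects (4.2). This defines a locally constant cocycle on $\mathcal G$, which proves the claim about translations.

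Let $\mathcal O$ be the poset of all $K_\sigma$-orbits in the spaces $X_\sigma$, ordered by the bridges. Kill every translation arrow that is a loop, and then contract each $K_\sigma$-orbit to a point. By (4.2), what remains of $\mathcal G$ is the edge-path groupoid of $\mathcal O$.

On finite points $K_\sigma$ acts freely, and $\pi_\sigma$ identifies its orbits with $M_\sigma$. So this part of $\mathcal O$ is the face poset of $Z$, and this part of $\mathcal G$ is equivalent to the fundamental groupoid of $Z$. Thus for finite $y$, the space $\tilde Z_y$ is the universal cover of a component of $Z$.

Now suppose the set $I$ of infinite coordinates of $y$ is nonempty. The set $I$ and the signs of these coordinates are constant along the orbit of $y$. Let $\mu$ be the intersection of the chains $\sigma$ for which $C_\sigma$ meets $I$. Then $I\subset D_\tau$ exactly when $\tau\subset\mu$.

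For such $\tau$, the $K_\tau$-orbits of points with the given infinite coordinates correspond to the elements of the finite set $M_\tau/\pi_\tau(\mathbb Z^I)$. In particular there are finitely many orbits. The maps $f_{\sigma\tau}$ induce injections of these sets, and all of them inject into the set belonging to the least element of $\mu$. The class in that set is constant along the orbit of $y$. The orbit meets $X_\tau$ exactly when this class comes from $M_{\max\tau}$. So the component of $y$ in $\mathcal O$ is the poset of nonempty subsets of an initial segment of $\mu$, which is contractible.

The stabilizer in $K_\tau$ of a point of the orbit is $K_I=\ker(\pi_\mu|\mathbb Z^I)$, independently of $\tau$. By (4.2), these loops commute with all generating arrows. Hence they form the whole isotropy group, and the cocycle shows that this group is $K_I$. It follows that $\tilde Z_y$ is the contractible poset just described.

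Finally, finite points are isolated, and a loop at any other point is an identity exactly when its cocycle vanishes. So the identity arrows form a closed set, and $\mathcal G$ is Hausdorff. ∎

**Proposition 4.2.** *All $H_j(\mathcal G)$ are finitely generated. If $P$ has an end, then $\Gamma(P)$ has a normal subgroup $\bigoplus_{\mathbb N}E$ whose quotient has a finite normal series with abelian or locally finite factors.*

*Proof.* Let $X^d$ be the set of points with at least $d$ infinite coordinates. It is closed and invariant, it is empty for large $d$, and the points of $X^d\setminus X^{d+1}$ are isolated in $X^d$. The homology of $\mathcal G$ restricted to $X^d\setminus X^{d+1}$ is a finite sum of homology groups of isotropy groups. These are finitely generated, since $H_*(E)\cong H_*(\mathbb Z)$. The long exact sequences of the pairs $(X^d,X^{d+1})$ give the first claim.

Let $N_d\le N(P)$ consist of the elements that are the identity, with identity arrows, at all points over $X^d$. These subgroups are normal in $\Gamma(P)$. We have $N_0=1$, and $N_d=N(P)$ for large $d$.

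An element of $N(P)$ is nontrivial on a compact set. So an element of $N_{d+1}$ is nontrivial at only finitely many points over $X^d$. Hence $N_{d+1}/N_d$ embeds in a finite product of restricted wreath products of isotropy groups with finitary symmetric groups. For $d\ge1$ it is therefore abelian-by-locally finite. The group $N_1$ is the whole of such a product. Its base group is $\bigoplus_{\mathbb N}E$, which is normal in $\Gamma(P)$, and the quotient of $N_1$ by it is locally finite. ∎

## 5. Finite presentation of $\Gamma(X\times\Lambda)$

**Theorem 5.1.** *For $r\ge3$, the group $\Gamma(X\times\Lambda)$ is finitely presented. Consequently, by Lemma 2.2(2), $\Gamma(P)$ is finitely generated whenever $P$ has at least three ends.*

In this section $N=N(X\times\Lambda)$, and $A$ is the finitary alternating group of $\Lambda$. For $\alpha\in A$ and clopen $U\subset X$, let $\alpha_U$ permute the tracks by $\alpha$ over $U$. These elements generate the group $C(X,A)$ of locally constant functions. For $\ell\in L$, let $\ell_j$ act as $\ell$ on the track $j$, and put $\ell_J=\prod_{j\in J}\ell_j$ for finite $J\subset\Lambda$. Let $N^0\le N$ be generated by all the $\alpha_U$ and $\ell_j$.

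### 5.1. A finitely presented cover

Put $U^\sigma_{c,i}=\{x\in X_\sigma:x_c\ge i\}$. Let $\mathcal B$ be the finite Boolean algebra generated by the $X_\sigma$ and the $U^\sigma_{c,i}$ with $|i|\le i_0$. We take $i_0\geq1$ so large that $\mathcal B$ contains all $\beta_{\sigma\tau}X_\sigma$ and all $\beta_{\sigma\tau}U^\sigma_{c,0}$.

Fix a finite symmetric generating set $\mathcal L$ of $L$. We require it to contain the $b_{\sigma\tau}$, generators of each $K_\sigma$, generators of each $\{k\in K_\sigma:k_c=0\}$, and for each $c\in D_\sigma$ some $k\in K_\sigma$ with $k_c=1$.

Let $\tilde N$ be generated by copies $L_j$ of $L$, for $j\in\Lambda$, and by the group of functions $X\to A$ that are constant on the atoms of $\mathcal B$. We impose the following relations, for $\ell,\ell'\in\mathcal L$, $3$-cycles $\alpha$, and $U\in\mathcal B$.

- **(N1)** $[\ell_i,\ell'_j]=1$ for $i\ne j$; $\;[\ell_j,\alpha_U]=1$ if $\alpha$ fixes $j$; and $\alpha_X\ell_j\alpha_X^{-1}=\ell_{\alpha(j)}$.
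- **(N2)** $\ell_J\alpha_U\ell_J^{-1}=\alpha_{\ell U}$ whenever $\ell U\in\mathcal B$, where $J=\operatorname{supp}\alpha$.
- **(N3)** $[w_j,\alpha_U]=1$ for every local relator $(w,U)$.

These relations hold in $N$, so $\tilde N$ maps onto $N^0$.

The group $\tilde N\rtimes H_r$ is finitely presented. Indeed, $L$ is finitely presented, and by Carmichael's presentation $A$ is generated by $3$-cycles subject to relations involving at most five points. So the generators and relators of $\tilde N$ each involve boundedly many tracks, and they form finitely many $H_r$-orbits. The group $H_r$ is finitely presented [Bro87]. Its pointwise stabilizers of finite sets are isomorphic to $H_r$, so the stabilizers of the generators are finitely generated. Thus it suffices to take one generator and one relator from each orbit, together with relations saying that each chosen generator commutes with generators of its stabilizer (compare [Cor06]).

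### 5.2. Idempotents

Let $Q$ be the quotient of $\tilde N$ by its center, and let $\iota(\alpha)=\alpha_X$. For finite $J\subset\Lambda$, let $Q_J$ be the centralizer in $Q$ of $\iota(\operatorname{Alt}(\Lambda\setminus J))$. Then
$$Q=\bigcup_JQ_J,\qquad [Q_J,Q_{J'}]=1\ \text{ if }J\cap J'=\emptyset,\qquad Q_\emptyset=1.\tag{5.1}$$

For the second statement, conjugation by $\iota(A)$ permutes the track indices of the generators. So an element of $Q_J$ can be written as a word whose indices outside $J$ avoid any given finite set, and words with disjoint index sets commute. The same argument shows that the centralizer of $\iota(A)$ in $\tilde N$ is central. If $g\in\tilde N$ centralizes $\iota(A)$ modulo the center, then $\alpha\mapsto[g,\iota(\alpha)]$ is a homomorphism from a perfect group to an abelian one. So $g$ is central, which is the third statement.

Each $\ell\in L$ defines an automorphism $\hat\ell$ of $Q$, by $\hat\ell(g)=\ell_Jg\ell_J^{-1}$ for $g\in Q_J$. This is an action of $L$, and it fixes $\iota(A)$.

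An *idempotent* is a homomorphism $e:A\to Q$ with $\iota(\gamma)e(\alpha)\iota(\gamma)^{-1}=e(\gamma\alpha\gamma^{-1})$ for all $\alpha,\gamma\in A$. It satisfies $e(\alpha)\in Q_{\operatorname{supp}\alpha}$. Its *complement* $e'(\alpha)=e(\alpha)^{-1}\iota(\alpha)$ is an idempotent whose image commutes with $e(A)$, and $e''=e$. Write $f\le e$ if $f(A)$ commutes with $e'(A)$. Equivalently, $e(\gamma)$ and $\iota(\gamma)$ act alike on $f(A)$ by conjugation.

A *representation* of a compact totally disconnected space $S$ is a homomorphism $\rho:C(S,A)\to Q$ that equals $\iota$ on the constants. Each $\rho_U(\alpha)=\rho(\alpha_U)$ is then an idempotent. Since $A$ is perfect, the group of elements $\alpha_{U\cap V}$ is the commutator of the corresponding groups for $U$ and $V$. Hence the clopen sets on which two representations agree form a Boolean algebra.

Two idempotents are *compatible* if they arise from one representation. If $f\le e$ then they are compatible, because $f$, $e'$ and $(fe')'$ have commuting images and product $\iota$.

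**Lemma 5.2.**

1. *If $f\le e$, then every element centralizing $e(A)$ centralizes $f(A)$. In particular $\le$ is transitive.*
2. *Any countable family of pairwise compatible idempotents comes from the coordinate sets of one representation of a product of copies of $\{0,1\}$.*

*Proof.* (1) Let $g\in Q_J$ centralize $e(A)$, and let $\alpha\in A$. Choose $\gamma$ so that the support of $\gamma\alpha\gamma^{-1}$ misses $J$. Then $f(\alpha)=e(\gamma)^{-1}f(\gamma\alpha\gamma^{-1})e(\gamma)$, and $g$ commutes with all three factors.

(2) We add one idempotent at a time. Let $\rho$ be a representation of $S=\{0,1\}^k$ whose coordinate idempotents are compatible with $f$. Let $Q^+$ be generated by the images of all idempotents $\le f$, and define $Q^-$ likewise for $f'$. By (1), $Q^+$ and $Q^-$ commute. Their intersection centralizes $f(A)$ and $f'(A)$, so it lies in $Q_\emptyset=1$.

By compatibility, $Q^+\times Q^-$ contains $\iota(A)$ and the images of the coordinate idempotents. It therefore contains the image of $\rho$. The two components of $\rho$ together define the required representation of $S\times\{0,1\}$. ∎

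**Lemma 5.3.** *There is a representation $\rho$ of $X$ that extends the given elements $\alpha_U$, $U\in\mathcal B$, and satisfies $\hat\ell\rho_U=\rho_{\ell U}$ for all $\ell\in L$ and all clopen $U$.*

*Proof.* Write $e_U$ for the idempotent given by $U\in\mathcal B$. By (N3) and Lemma 5.2(1),
$$\hat wf=f\quad\text{for every local relator $(w,U)$ and every }f\le e_U.\tag{5.2}$$

Define $e^\sigma_{c,i}=\hat k\,e_{U^\sigma_{c,0}}$, where $k\in K_\sigma$ has $k_c=i$. By (N2) this does not depend on $k$, and it equals $e_{U^\sigma_{c,i}}$ for $|i|\le i_0$. Translating relations that hold in $\mathcal B$ gives $e^\sigma_{c,i+1}\le e^\sigma_{c,i}\le e_{X_\sigma}$.

We check that these idempotents and the $e_{X_\sigma}$ are pairwise compatible. Two with the same $\sigma$ and $c$ are comparable, by transitivity. For different $\sigma$, transitivity shows that one lies below the complement of the other. For the same $\sigma$ and different coordinates, (4.1) shows that the pair is a translate of a pair from $\mathcal B$.

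Lemma 5.2(2) now gives a representation of a product of copies of $\{0,1\}$. The space $X$ is the closed subset of this product defined by two conditions: the $X_\sigma$ form a partition, and $U^\sigma_{c,i+1}\subset U^\sigma_{c,i}\subset X_\sigma$. The representation is trivial on each clopen set that these conditions exclude. So it descends to a representation $\rho$ of $X$, which agrees with the $e_U$ on $\mathcal B$.

Equivariance under $K_\sigma$ need only be checked on generating sets. It holds inside $X_\sigma$ by definition, and outside $X_\sigma$ by (5.2).

Now let $b=b_{\sigma\tau}$. The clopen sets $U\subset X_\sigma$ with $\hat b\rho_U=\rho_{bU}$ form a Boolean algebra. By (N2) it contains $X_\sigma$ and the $U^\sigma_{c,0}$. It is $K_\sigma$-invariant, since (5.2) gives
$$\hat b\rho_{kU}=\hat b\hat k\rho_U=\hat k'\hat b\rho_U=\rho_{k'bU}=\rho_{bkU}.$$
So it contains all clopen subsets of $X_\sigma$. Subsets of $bX_\sigma$ are handled by $b^2=1$, and the rest of $X$ by (5.2). ∎

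### 5.3. The kernel is central

**Lemma 5.4.** *The kernel of $\tilde N\to N^0$ is central.*

*Proof.* Let $g$ be a word in the generators whose track indices lie in a finite set $J$. Fix distinct $u,v\in\Lambda\setminus J$. For $j\in J$, define in $Q$
$$T(\ell,U,j)=\ell_j\,\rho_U\bigl((j\,u\,v)\bigr)\,\ell_j^{-1}=\ell_J\,\rho_U\bigl((j\,u\,v)\bigr)\,\ell_J^{-1}.$$
Conjugation by $\ell'_i$, with $i\in J$, replaces $\ell$ by $\ell'\ell$ if $i=j$, and has no effect otherwise. If $\operatorname{supp}\alpha\subset J$, then $\ell_J^{-1}\rho_V(\alpha)\ell_J=\rho_{\ell^{-1}V}(\alpha)$ by Lemma 5.3. So conjugation by $\rho_V(\alpha)$ replaces $j$ by $\alpha(j)$ if $\ell U\subset V$, and has no effect if $\ell U\cap V=\emptyset$.

Fix $x\in X$. By induction on the length of $g$, there are $\ell$ and $j'$ such that
$$g\,T(1,U,j)\,g^{-1}=T(\ell,U,j')$$
for all clopen $U$ in a small neighborhood of $x$. Moreover, the image of $g$ in $N$ moves $(x,j)$ to the track $j'$ along the arrow $[\ell,x]$.

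Suppose this image is trivial. Then $j'=j$, and $\ell$ is a product of elements $hw^{\pm1}h^{-1}$, where $(w,W)$ is a local relator and $x\in hW$. By (N3) and Lemma 5.3, $(hwh^{-1})_j=\hat h(w_j)$ centralizes $\rho_{hW}(A)$. By Lemma 5.2(1), $\ell_j$ centralizes $\rho_U(A)$ for small $U$. So $g$ commutes with $T(1,U,j)$.

By compactness of $X$, the element $g$ commutes with $\iota((j\,u\,v))$ for all $j\in J$. The same holds for the remaining $j\neq u,v$, by (5.1). These $3$-cycles generate $A$, so $g\in Q_\emptyset=1$. ∎

*Proof of Theorem 5.1.* Let $g\in N$, and choose tracks $u,v$ on which $g$ is trivial. For every other track $j$, the element $g(j\,u\,v)g^{-1}$ is a product of elements $\ell_{j'}(j'\,u\,v)_U\ell_{j'}^{-1}$. So $N^0$ contains the normal closure of $A$ in $N$.

Any element of $N$ can be conjugated by $A$ so that it misses any given finite set of tracks. It follows that $N/N^0$ is abelian. It also follows that $N/N^0$ acts trivially on $H_*(N^0)$: on a finite subset of $N^0$, conjugation by $g$ agrees with conjugation by $g\alpha g^{-1}\alpha^{-1}\in N^0$ for a suitable $\alpha\in A$.

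By Propositions 2.3 and 4.2, $H_1(N)$ and $H_2(N)$ are finitely generated. So are $H_1(\tilde N)$ and $H_1(N^0)$, which are quotients of $H_1(L)$. The Hochschild–Serre spectral sequence for $N^0\lhd N$ now shows that $H_2(N^0)$ is finitely generated.

The central kernel $C$ of Lemma 5.4 lies in an exact sequence $H_2(N^0)\to C\to H_1(\tilde N)$, so it is finitely generated. Thus $N^0\rtimes H_r$ is finitely presented. It maps onto $N^0H_r$ with kernel isomorphic to $N^0\cap H_r$. This group contains the simple group $A$ with index at most two, so the kernel is normally generated by two elements. Hence $N^0H_r$ is finitely presented.

Finally, $\Gamma(X\times\Lambda)=NH_r$, and each element of $H_r$ conjugates a given element of $N$ as some element of $A$ does. So $N^0H_r$ is normal in $\Gamma(X\times\Lambda)$ with finitely generated abelian quotient. ∎

## 6. Brown's criterion and the piece complexes

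A space is *$m$-acyclic* if it is nonempty and its reduced homology vanishes in degrees at most $m$.

### 6.1. A version of Brown's criterion

Let $\Gamma$ be of type $FP_m$, with $m\ge1$. Fix a partial resolution $F_m\to\dots\to F_0\to\mathbb Z$ by finitely generated free modules, and put $V_\Gamma=\ker(F_m\to F_{m-1})$. Then $\Gamma$ is of type $FP_{m+1}$ exactly when $V_\Gamma$ is finitely generated.

For a subgroup $\Delta$ of type $FP_m$, choose a $\Delta$-linear chain map $f:F^\Delta_*\to F_*$ over $\mathbb Z$. We also write $V_\Delta$ for the image $f(V_\Delta)\subset V_\Gamma$. The next lemma is a form of the comparison lemma in [BM26, §2].

**Lemma 6.1.** *If a finitely generated subgroup $S\le\Gamma$ centralizes $\Delta$, then $S$ fixes $V_\Delta$ pointwise modulo a finitely generated submodule of $V_\Gamma$.*

*Proof.* For a generator $s$ of $S$, both $f$ and $sf$ are $\Delta$-linear chain maps over $\mathbb Z$. Choose a chain homotopy $h$ between them in degrees below $m$. Then $sf_m-f_m-h_{m-1}d$ maps the finitely generated module $F_m^\Delta$ into $V_\Gamma$. On $V_\Delta$ it agrees with $(s-1)f$. ∎

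**Lemma 6.2.** *Let $\Gamma$ act on a compact totally disconnected space $S$ and on a cell complex $\mathcal K$. Suppose that in dimensions at most $m+1$ there are finitely many orbits of cells, and that the stabilizer $\Gamma_e$ of each such cell $e$ fixes it pointwise and is of type $FP_m$.*

*Suppose that each cell $e$ is equivariantly assigned a clopen set $S_e\subset S$, contained in the sets assigned to its faces. Suppose that for every $\lambda\in S$ the subcomplex $\mathcal K_\lambda=\{e:\lambda\in S_e\}$ is $m$-acyclic. Then there is a finitely generated submodule $V_0\subset V_\Gamma$ such that, for every $\lambda\in S$,*
$$V_\Gamma=V_0+\sum_{v\text{ a vertex of }\mathcal K_\lambda}V_{\Gamma_v}.$$
*Here the subgroups $V_{\Gamma_v}$ are chosen so that $V_{\Gamma_{gv}}=gV_{\Gamma_v}$.*

*Proof.* Let $C=C(S,\mathbb Z)$ and $\mathcal A=C\rtimes\Gamma$. Put $C_p=\bigoplus_{\dim e=p}C(S_e,\mathbb Z)$. The complex of $\mathcal A$-modules
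$$C_{m+1}\to\dots\to C_0\to C\to0$$
is exact, because its stalk at $\lambda$ is the augmented chain complex of $\mathcal K_\lambda$.

Each $C_p$ with $p\le m+1$ is of type $FP_m$ over $\mathcal A$. Indeed, it is a finite sum of modules with partial resolutions $\mathbb Z\Gamma\otimes_{\Gamma_e}(C(S_e,\mathbb Z)\otimes F^{\Gamma_e}_*)$, whose terms are finitely generated projective. Hence $C'=\ker(C_0\to C)$ is of type $FP_m$.

The module $C$ has the partial resolution $C\otimes F_*$, with top kernel $C\otimes V_\Gamma$. Let $W$ be the quotient of $C\otimes V_\Gamma$ by the sum of the subgroups $C(S_v,\mathbb Z)\otimes V_{\Gamma_v}$ over all vertices $v$. The quotient map represents a class $\xi\in\operatorname{Ext}^{m+1}_{\mathcal A}(C,W)$ that vanishes when pulled back to $C_0$. So $\xi$ comes from $\operatorname{Ext}^m_{\mathcal A}(C',W)$.

Since $C'$ is of type $FP_m$, the class $\xi$ dies in $W/W_0$ for some finitely generated submodule $W_0$. This means that the surjection $C\otimes V_\Gamma\to W/W_0$ extends to $C\otimes F_m$. So $W$ is finitely generated, and it is the image of $C\otimes V_0$ for some finitely generated $V_0$. Now take stalks at $\lambda$. ∎

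### 6.2. The ray complex

Let $\mathcal P(P)$ be the simplicial complex whose vertices are the embeddings $R\to P$, and whose simplices are the sets of embeddings with pairwise disjoint images. It is the analog of the piece complex of [HKUW25], and the following argument is the one used for Houghton's groups in [Bro87].

**Lemma 6.3.** *If $P$ has $r\geq1$ ends, then $\mathc P(P)$ is $(r-2)$-connected.*

*Proof.* Color each vertex by its end. The complex is flag, and adjacent vertices have different colors. Any finite set of vertices avoiding a color has a common neighbor of that color, namely a far tail of the corresponding ray. We show by induction on $r$ that these three properties imply $(r-2)$-connectivity. The case $r=1$ is clear.

The complex is obtained from the subcomplex on the first $r-1$ colors by coning off links. These links are $(r-3)$-connected by induction. So the inclusion of that subcomplex is surjective on homotopy groups in degrees at most $r-2$. It is also null-homotopic on finite subcomplexes, by the common neighbor property. ∎

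### 6.3. The orthant complex

Choose finite intervals $W_\sigma\subset M_\sigma$ with $f_{\sigma\tau}(W_\sigma)\subset W_\tau$. We take $W_\sigma$ to have length at least $\sum_{c\in D_\sigma}|\pi_\sigma(e_c)|$, where $e_c$ is the basis vector of $c$. Let $\mathcal S_\sigma$ be the subcomplex of the standard cubulation of $\mathbb R^{D_\sigma}$ formed by the cubes $q=\prod q_c$ whose vertices all lie in $\pi_\sigma^{-1}(W_\sigma)$. The group $K_\sigma$ acts on it freely and cocompactly.

**Lemma 6.4.** *For at most $n+2$ coordinates $c$, choose a nonempty interval $I_c$ with integer or infinite endpoints. The subcomplex of $\mathcal S_\sigma$ defined by the conditions $q_c\subset I_c$ is acyclic.*

*Proof.* If $D_\sigma=\emptyset$, the complex is a point. Otherwise some $c_0\in C_\sigma$ is unconstrained, and $\pi_\sigma(e_{c_0})=1$. Project along $c_0$ to a product of intervals and lines. By the choice of $W_\sigma$, the cells lying over any cube of that product form a nonempty interval. Filtering by the dimension of this cube shows that the projection is a homology isomorphism. ∎

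For $x\in X_\sigma$ and $a\in\mathbb Z^{D_\sigma}$, define the *orthant*
$$O(x,a)=\{y\in X_\sigma:\operatorname{sgn}(y_c-a_c)=\operatorname{sgn}(x_c-a_c)\text{ for all }c\}.$$
For a cube $q$, let $O^-(x,q)$ be the intersection and $O^+(x,q)$ the union of the sets $O(x,a)$, over the vertices $a$ of $q$. Changing one $a_c$ by $1$ gives nested orthants, so both sets are again orthants. For fixed $q$, the sets $O^-(x,q)$ form a finite partition of $X_\sigma$, and $O^-(x,q)$ determines $O^+(x,q)$.

Let $P$ have at least two ends. We build a $\Gamma(P)$-complex $\mathcal K(P)$ with clopen sets $\hat P_e\subset\hat P$ in three stages.

1. The cube complex $\mathcal K_\sigma$ has a cube for each triple $(q,O^-(x,q),\phi)$, modulo translation by $K_\sigma$. Here $q$ is a cube of $\mathcal S_\sigma$, and $\phi:O^+(x,q)\to P$ is an embedding. Faces are given by restriction. The clopen set assigned to this cube is $\phi(O^-(x,q))$.
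2. The bridges induce cubical maps $\mathcal K_\sigma\to\mathcal K_\tau$ that preserve the assigned sets. By (4.2), these maps form a commutative diagram. Take its homotopy colimit.
3. Add a vertex for each embedding $\psi:R\to P$, and assign to it the closure of its image. Join $\psi$ to its restriction to the tail $X\times\{1,2,\dots\}\cong R$. Fix a vertex $a_\sigma$ of each $\mathcal S_\sigma$, and also join $\psi$ to each vertex $(a_\sigma,O(x,a_\sigma),\psi|_{O(x,a_\sigma)\times\{0\}})$. Each new edge is directed away from $\psi$ and is assigned the set of its terminal vertex.

By Lemma 2.2(1), there are finitely many orbits of cells. The stabilizer of a cell fixes it pointwise, and equals $\Gamma(P')$ for an object $P'$ with at most one end fewer than $P$. For a vertex $v$, the object $P'$ is the complement of the assigned set, which we denote by $P_v$ when regarded as a subobject of $P$.

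**Theorem 6.5.** *For every $\lambda\in\hat P$, the subcomplex $\mathcal K(P)_\lambda$ is $n$-acyclic.*

*Proof.* Suppose first that $\lambda$ is an end. The subcomplex consists of the embeddings of $R$ with that end. Each has one outgoing edge, there are no directed cycles, and any two have a common tail. So the subcomplex is a tree.

Now let $\lambda\in P$ lie over $y\in X$. Each vertex from stage 3 has exactly one outgoing edge in $\mathcal K(P)_\lambda$, and it reaches a vertex from stage 1 in finitely many steps. We may therefore ignore stage 3.

A cube of $\mathcal K_\sigma$ whose assigned set contains $\lambda$ determines a point $x=\phi^{-1}(\lambda)$ and an arrow $\gamma:x\to y$, up to translation. Translations act freely on such arrows, by Proposition 4.1. So $(\mathcal K_\sigma)_\lambda$ is a disjoint union of complexes $\mathcal K_\gamma$ indexed by $\Pi_\sigma(y)$. The cubes of $\mathcal K_\gamma$ are the pairs $(q,\phi)$, where $q$ is a cube of $\mathcal S_\sigma$ and $\phi$ is an embedding of $O^+(x,q)$ that takes $x$ to $\lambda$ along $\gamma$.

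The homotopy colimit $\tilde Z_y$ of the sets $\Pi_\sigma(y)$ is $n$-connected. So it suffices to prove that each $\mathcal K_\gamma$ is $n$-acyclic. We show that any finitely many cubes $(q_i,\phi_i)$ lie in an $n$-acyclic subcomplex.

*Boxes.* Partition $\bar{\mathbb Z}$ into the points of $[-k,k]$ and two half-lines, and partition $X_\sigma$ into the resulting product *boxes*. For large $k$, each domain $O^+(x,q_i)$ is a union of boxes. Since $\mathcal G$ is Hausdorff, we may also assume that on each box any two of the $\phi_i$ defined there agree everywhere or nowhere. In particular, they all agree on the box $B_0$ containing $x$.

Let $\phi_0:X_\sigma\to P$ agree with the $\phi_i$ on $B_0$, and send the rest of $X_\sigma$ identically into a track that no $\phi_i$ uses. Let $\Phi$ be the set of embeddings of $X_\sigma$ that equal one $\phi_i$ on some of the boxes in its domain, and equal $\phi_0$ on all other boxes. For $\psi\in\Phi$, let $\mathcal T(\psi)$ be the set of boxes on which $\psi$ differs from $\phi_0$. The restrictions of the elements of $\Phi$ to the sets $O^+(x,q)$ form a subcomplex $\mathcal K'\subset\mathcal K_\gamma$ containing the given cubes.

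*Splitting the chain complex.* For $\mathcal T\subset\mathcal T(\psi)$, let $\psi^{\mathcal T}$ equal $\psi$ on the boxes of $\mathcal T$ and $\phi_0$ elsewhere. The elements
$$[\psi]=\sum_{\mathcal T\subset\mathcal T(\psi)}(-1)^{|\mathcal T(\psi)\setminus\mathcal T|}\,\psi^{\mathcal T}$$
form a basis of $\mathbb Z\Phi$. If $O^+(x,q)$ misses a box of $\mathcal T(\psi)$, then the restriction of $[\psi]$ to $O^+(x,q)$ is zero.

The remaining $\psi$ have distinct restrictions to $O^+(x,q)$, by the choice of $k$, and every restriction of an element of $\Phi$ is one of these. By triangularity, the corresponding $[\psi]$ restrict to a basis of the group of chains of $\mathcal K'$ over $q$. Hence
$$C_*(\mathcal K')\cong\bigoplus_{\psi\in\Phi}C_*(\mathcal S_\sigma,\mathcal S_\psi),$$
where $\mathcal S_\psi$ is the subcomplex of cubes $q$ for which $O^+(x,q)$ misses some box of $\mathcal T(\psi)$. We have $\mathcal S_{\phi_0}=\emptyset$, and $\mathcal S_\sigma$ is acyclic by Lemma 6.4. It remains to show that $\mathcal S_\psi$ is $n$-acyclic for $\psi\ne\phi_0$.

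*The subcomplexes $\mathcal S_\psi$.* An orthant misses a box $B=\prod B_c$ exactly when it does so in some coordinate $c$, and then $x_c\notin B_c$. If $B_c$ lies to the right of $x_c$, the orthant $O(x,a)$ misses $B$ in this coordinate exactly when $x_c\le a_c\le\min B_c$. If $B_c$ lies to the left, the condition is $\max B_c\le a_c\le x_c$.

For fixed $c$, these intervals all have $x_c$ as an endpoint. So their union over $B\in\mathcal T(\psi)$ is an interval $I_c$. Since $B_0\notin\mathcal T(\psi)$ and $\mathcal T(\psi)\neq\emptyset$, at least one $I_c$ is nonempty. Thus $\mathcal S_\psi$ is the union of the subcomplexes $\{q:q_c\subset I_c\}$ with $I_c\neq\emptyset$. By Lemma 6.4, any $n+2$ or fewer of them have acyclic intersection. The Mayer–Vietoris spectral sequence shows that $\mathcal S_\psi$ is $n$-acyclic. ∎

### 6.4. Raising the degree

**Proposition 6.6.** *Put $r_1=3$ and $r_{m+1}=r_m+m+4$. For $1\le m\le n$, the group $\Gamma(P)$ is of type $FP_m$ whenever $P$ has at least $r_m$ ends.*

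*Proof.* The case $m=1$ is part of Theorem 5.1. Assume the statement for some $m<n$. Let $P$ have at least $r_{m+1}$ ends, and put $\Gamma=\Gamma(P)$. We show that $\Gamma$ acts trivially on $V_\Gamma$ modulo a finitely generated submodule.

Apply Lemma 6.2, with $S$ a point, to the ray complex of $P$. Then apply it to the ray complexes of the complements of one and of two embedded rays. The hypotheses hold by Lemmas 2.2 and 6.3 and by induction. We conclude that, modulo a finitely generated submodule, $V_\Gamma$ is generated by finitely many subgroups $V_{\Gamma(P')}$. For each of them $P=P'\sqcup B$, where $B$ is a union of three embedded rays.

Fix one such $P'$, and apply Lemma 6.2 to the action of $\Gamma(P')$ on $\hat P'$ and $\mathcal K(P')$. This is allowed by Theorem 6.5 and induction. For a vertex $v$, the stabilizer $\Gamma(P'\setminus P_v)$ is centralized by $\Gamma(P_v\sqcup B)$, which is finitely generated by Theorem 5.1. There are finitely many orbits of vertices. So Lemmas 6.1 and 6.2 give a finitely generated submodule $V_0\subset V_\Gamma$ such that, in $V_\Gamma/V_0$:

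- for every vertex $v$, the group $\Gamma(P_v\sqcup B)$ fixes $V_{\Gamma(P'\setminus P_v)}$ pointwise;
- for every $\lambda\in\hat P'$, the group $V_{\Gamma(P')}$ is the sum of the groups $V_{\Gamma(P'\setminus P_v)}$ over the vertices $v$ of $\mathcal K(P')_\lambda$.

Let $z\in V_{\Gamma(P')}$ and $\lambda\in\hat P'$. Write $z$ as a finite sum as in the second item, and let $U$ be the intersection of the sets assigned to the vertices that occur. Then $U$ is a clopen neighborhood of $\lambda$, and $\Gamma(U\sqcup B)$ fixes $z$ modulo $V_0$.

By compactness, there is a partition $P'=U_1\sqcup\dots\sqcup U_k$ such that every $\Gamma(U_i\sqcup B)$ fixes $z$ modulo $V_0$. By Lemma 2.2(2), so does all of $\Gamma$.

Enlarge $V_0$ so that it serves for each of the finitely many $P'$ and contains the finitely generated submodule from the first step. Then $V_\Gamma/V_0$ is a trivial module, and hence a quotient of the coinvariants $H_0(\Gamma;V_\Gamma)$. These lie in an exact sequence
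$$0\to H_{m+1}(\Gamma)\to H_0(\Gamma;V_\Gamma)\to H_0(\Gamma;F_m).$$
By Propositions 2.3 and 4.2, $H_{m+1}(\Gamma)$ is finitely generated. So $V_\Gamma$ is finitely generated. ∎

## 7. Proof of Theorem 1.2

*Proof of Theorem 1.2.* For a group $F$, let $F^\sharp$ be the semidirect product with $\mathbb Z$, acting by shifts, of the group of functions $\mathbb Z\to F$ that are trivial near $-\infty$ and constant near $+\infty$. This group of functions is a directed union of finite powers of $F$. Embed $F$ in it as the functions supported at $0$. Let
$$E_0=G\cup G^\sharp\cup G^{\sharp\sharp}\cup\cdots,\qquad E=E_0\wr\mathbb Z.$$
A word in $F^\sharp$ is trivial exactly when its shift exponent is zero and finitely many computable words in $F$ are trivial. The same holds for wreath products with $\mathbb Z$. So $E$ is recursively presented.

For $g\in F$, let $\varphi(g)\in F^\sharp$ equal $g$ on the positive integers and $1$ elsewhere. Let $u$ be the shift to the left. Then $\varphi$ is a homomorphism and $g=u\varphi(g)u^{-1}\varphi(g)^{-1}$. Thus every finitely generated subgroup of $E_0$ admits such a pair $(\varphi,u)$ in $E_0$. This says that $E_0$ is binate, and binate groups are acyclic [Ber89].

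Hence the base group of $E$ is acyclic, and the top copy of $\mathbb Z$ includes into $E$ by a homology isomorphism. Its generator $t$ normally generates $E$, because $E/\langle\!\langle t\rangle\!\rangle\cong H_1(E_0)=0$.

Given $n$, let $Z$ be the complex of Theorem 3.2 and let $\mathcal G$ be its groupoid. Let $\Gamma=\Gamma(X\times\Lambda)$, with $r=r_n$ rays. This group is finitely presented by Theorem 5.1 and of type $FP_n$ by Proposition 6.6. So it is of type $F_n$. Proposition 4.2 gives the exact sequence. ∎

*Proof of Theorem 1.1 and Corollary 1.3.* The quotient $\bar\Gamma$ in Theorem 1.2 is elementary amenable. So $\Gamma$ belongs to every class of groups that contains $G$ and is closed under finite products, directed unions, and extensions with elementary amenable quotient. The classes of amenable groups, of elementary amenable groups, and of groups without nonabelian free subgroups have these closure properties. So do the classes of sofic groups [ESz06] and of groups with the Haagerup property [CCJJV01, §6.1].

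For Corollary 1.3(2), apply Theorem 1.1 to Hall's universal group [Hal59]. It is the union of a computable chain of finite symmetric groups, and it contains every countable locally finite group. ∎
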